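\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Char}{\mathfrak{X}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\renewcommand{\phi}{\varphi}

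\begin{document}
\title{Schottky groups that are not limits of Veech groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study subgroups of Veech groups of compact translation surfaces, with no
bound on the genus. Near any torsion-free non-uniform lattice other than the
group of the thrice-punctured sphere, all of these subgroups lie on a proper
algebraic subvariety of the character variety, whose codimension is at least
twice the genus of the lattice. Hence in each rank $r\ge2$ there is an open set
of Schottky groups none of which is contained in a Veech group, or in a
geometric limit of Veech groups. The once-punctured torus groups that occur in
such limits form a discrete set and have algebraic traces.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:intro}

\subsection{From short intervals to Veech groups}

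Suppose that an algebraic integer $x$ lies in $[0,1]$ together with all of its
Galois conjugates. The product of the conjugates of $x(1-x)$ is then an integer
of absolute value less than $1$, and so $x$ is $0$ or $1$. This argument, which
Fekete \cite{Fe} turned into a general theory, is robust. It survives if we
thicken the interval a little, and even if we let a small proportion of the
conjugates wander about a bounded region. An approximate hypothesis leads to an
exact equation.

We will apply this principle to the question of which Fuchsian groups arise
from affine symmetries of compact translation surfaces (see the problem list
\cite{HMSZ}). When the genus is allowed to grow, such groups have interesting
limits. Bowman \cite{Bo} showed that the Arnoux--Yoccoz surfaces converge to a
surface of infinite genus, whose Veech group is a limit of subgroups of their
Veech groups, and he proposed a general study of such limits. The familiar
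arithmetic restrictions can disappear in the process: his limit group contains
a matrix of trace $5/2$. One might therefore expect that any Schottky group can
be perturbed into a Veech group of sufficiently large genus.

In this paper we show that this is false. If a subgroup of a Veech group is
close to a lattice, other than that of the thrice-punctured sphere, then its
traces satisfy polynomial equations that do not depend on the translation
surface or on its genus (Theorem~\ref{T:main}). It follows that whole open sets
of Schottky groups are forbidden (Corollary~\ref{C:open}). In fact, in a given
rank, subgroups of Veech groups are nowhere dense among Schottky groups whose
critical exponent is close enough to $1$, apart from those having a pair of
pants with three short cuffs (Theorem~\ref{T:exponent}). Among once-punctured
tori, only a discrete set of algebraic points can be reached as limits
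(Corollary~\ref{C:tori}). The exceptional case of the thrice-punctured sphere
is discussed in the Appendix.

\subsection{Background on Veech groups}\label{S:background}

By a \emph{translation surface} we mean a pair $(X,\omega)$, where $X$ is a
compact connected Riemann surface and $\omega=dx+i\,dy$ is a nonzero
holomorphic $1$-form. Let $\Aff(X,\omega)$ be the group of
orientation-preserving homeomorphisms that are affine in the coordinates
$(x,y)$. Their derivatives form the \emph{Veech group}
$\Gamma(X,\omega)\subset\SL_2(\R)$.

\begin{definition}
A homomorphism from a finitely generated free group to $\SL_2(\R)$ is a
\emph{Veech representation} if its image is contained in $\Gamma(X,\omega)$ for
some translation surface $(X,\omega)$.
\end{definition}

A Veech representation need not be faithful, and its conjugates are again Veech
representations. Quadratic differentials give nothing more, as one sees by
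passing to the orientation double cover. If a sequence of Veech groups
converges geometrically to $\Gamma_\infty$, then every representation of a
finitely generated free group in $\Gamma_\infty$ is a limit of Veech
representations, since the generators can be approximated separately.

Veech groups are discrete and never cocompact \cite{Ve}, and their traces are
algebraic integers in a number field (see \cite{KS,McM}). When the Veech group
is a lattice, M\"oller \cite{Mo} showed that its Galois conjugates underlie
variations of Hodge structure. There are finiteness theorems in fixed genus
\cite{SW}, and for lattices of bounded coarea whose trace fields have bounded
degree \cite{BCDP}. In unbounded genus, on the other hand, a great many
subgroups of $\SL_2(\Z)$ are Veech groups \cite{EM}. To our knowledge, no
Schottky group was previously known not to be a limit of Veech representations.

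The proof has three parts. In \S\ref{S:hodge} we show that M\"oller's
conclusion holds approximately for groups near a lattice, uniformly in the
genus. In \S\ref{S:hol} we count the parameters of the representations that
appear in that conclusion. In \S\ref{S:main} we find that there are too few of
them to accommodate a Zariski dense set of Galois orbits.

The following notation is used throughout. Let $B$ be a complete oriented
hyperbolic surface of finite area, with genus $h$ and $n\ge1$ cusps, and let
$\overline B$ be its compactification. The group $\Pi=\pi_1(B)$ is free of rank
$2h+n-1$. Let $c_1,\dots,c_n$ be the positively oriented peripheral elements of
a standard presentation, and let
\[
\rho_0:\Pi\to\SL_2(\R)
\]
be any lift of the uniformizing representation, so that $B=\HH/\rho_0(\Pi)$.
The variety $\Char$ of $\SL_2(\C)$-characters of $\Pi$ is irreducible, is
defined over $\Q$, and has dimension $6h-6+3n$. There are finitely many
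elements of $\Pi$ such that the trace of any element is an integer polynomial
in their traces \cite{Hor}. We use them to embed $\Char$ in $\C^N$, and we
write $\chi_\rho\in\Char$ for the character of $\rho$.

\section{From Galois conjugates to holomorphic maps}\label{S:hodge}

\subsection{Planes in cohomology}

We begin by collecting the standard facts that we need about a translation
surface.

\begin{lemma}\label{L:planes}
Let $\rho:\Pi\to\Gamma(X,\omega)$ be a Veech representation, and set
$W=H^1(X;\C)$. Then the coordinates of $\chi_\rho$ are algebraic integers, and
$\Pi$ acts on $W$ with the following properties.
\begin{enumerate}
\item Every Galois conjugate of $\chi_\rho$ is the character of an invariant
complex $2$-plane $V\subset W$, on which $\Pi$ acts with determinant $1$.
\item The action preserves a nondegenerate Hermitian form $Q$. There are
maximal $Q$-positive subspaces $W_t^+$, depending holomorphically on $t\in\HH$,
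such that $\gamma W^+_t=W^+_{\rho(\gamma)t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Because $\Pi$ is free, $\rho$ lifts to $\Aff(X,\omega)$. Let an affine map
$\phi$ act on cohomology by $(\phi\inv)^*$. The plane spanned by $dx$ and $dy$
is invariant and has character $\chi_\rho$. Thus the eigenvalues of
$\rho(\gamma)$ are eigenvalues of an integer matrix. An automorphism $\sigma$
of $\C$ acts on $W=H^1(X;\Q)\otimes\C$, commutes with $\Pi$, and carries this
plane to one with character $\sigma\circ\chi_\rho$. This proves (1).

The form $dx-t\,dy$ defines a complex structure on $X$, taken with the opposite
orientation, which varies holomorphically with $t$. Let $W_t^+$ consist of the
classes of its holomorphic $1$-forms, and let
$Q(\alpha,\beta)=i\int\alpha\wedge\bar\beta$ for that orientation. An affine
map with derivative $A$ carries $dx-t\,dy$ to a multiple of $dx-(At)\,dy$. Now
(2) follows from the Riemann bilinear relations and the holomorphy of the
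period map.
\end{proof}

\subsection{The Hodge norm on a plane}

Let $W_t^-$ be the $Q$-orthogonal complement of $W_t^+$. The \emph{Hodge inner
product} at $t$ makes these two spaces orthogonal, and equals $Q$ on $W_t^+$
and $-Q$ on $W_t^-$. Fix any plane $V\subset W$ and a basis of $V$. Let $H(t)$
and $J$ be the $2\times2$ matrices of the Hodge inner product and of $Q$, so
that the squared norm of a column vector $v$ is $\bar v^\top H(t)v$.

Given $t$, identify $\HH$ with the unit disk by a coordinate $z$ vanishing at
$t$, and set
\[
S=H\inv J,\qquad \Theta=-\tfrac12H\inv\partial H,\qquad
\Theta^*=-\tfrac12H\inv\bar\partial H,
\]
where $\partial=\partial/\partial z$. Adjoints and operator norms are taken
with respect to $H(t)$. The next lemma is a form of the curvature computation
for Hodge bundles; compare Forni's variational formulas \cite{Fo}. What matters
here is that no constant depends on $\dim W$.

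\begin{lemma}\label{L:norm}
The following hold at $z=0$.
\begin{enumerate}
\item $S$ is self-adjoint and $\|S\|\le1$.
\item $\|H\inv\partial^a\bar\partial^bH\|\le C_{a,b}$, where $C_{a,b}$ depends
only on $a$ and $b$.
\item $\|(S+1)\Theta\|^2+\|(S-1)\Theta^*\|^2\le\partial\bar\partial\log\det H$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is immediate. Write $W=W^+\oplus W^-$ and $\inner\cdot\cdot$
for the decomposition and the inner product at $z=0$. Then $W_z^+$ is the graph
of a strict contraction $K(z):W^+\to W^-$, which is holomorphic in $z$ and
vanishes at $0$. The space $W_z^-$ consists of the vectors $(K^*y,y)$, and the
component of $v=(v_+,v_-)$ in it has $y=(1-KK^*)\inv(v_--Kv_+)$. Hence the
squared Hodge norm of $v$ at $z$ is
\begin{equation}\label{Eq:norm}
\inner{G(z)v}{v}=Q(v,v)+2\inner{(1-KK^*)\inv(v_--Kv_+)}{v_--Kv_+}.
\end{equation}
By Cauchy's estimate, the Taylor coefficients of $K$ have norm at most $1$. The
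derivatives of the operator $G$ at $0$ are therefore bounded by universal
constants. If $P$ is the orthogonal projection onto $V$, then
$H(0)\inv H(z)=PG(z)|_V$, which gives (2).

Define $\theta(v_+,v_-)=(0,K'(0)v_+)$. Expanding \eqref{Eq:norm}, we find
\[
\partial G(0)=-2\theta,\qquad \bar\partial G(0)=-2\theta^*,\qquad
\partial\bar\partial G(0)=2(\theta^*\theta+\theta\theta^*).
\]
Thus $\Theta=P\theta|_V$. In terms of the Hilbert--Schmidt norm,
\begin{align*}
\partial\bar\partial\log\det H
&=2\|\theta P\|_2^2+2\|\theta^*P\|_2^2-4\|P\theta P\|_2^2\\
&=2\|(1-P)\theta P\|_2^2+2\|(1-P)\theta^*P\|_2^2.
\end{align*}
Let $v,w\in V$. Since $\theta v\in W^-$, we have
$Q(\theta v,w)=-\inner{\theta v}{w}=-\inner{\Theta v}{w}$, and so
\[
|\inner{(S+1)\Theta v}{w}|=|Q(\Theta v-\theta v,w)|
\le\|(1-P)\theta v\|\,\|w\|.
\]
Likewise, $\theta^*v\in W^+$ gives
$|\inner{(S-1)\Theta^*v}{w}|\le\|(1-P)\theta^*v\|\,\|w\|$. This proves (3).
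\end{proof}

\subsection{Passing to the limit}

As the genus grows, we make no attempt to take a limit of the surfaces or of
their cohomology. It is enough to take a limit of the matrices $H(t)$.

\begin{definition}
A character of $\Pi$ is \emph{unitary} if it comes from a representation in
$\SU(2)$. It is \emph{holomorphic} if it comes from a representation
$\rho:\Pi\to\SL_2(\R)$ for which there is a nonconstant holomorphic map
$f:\HH\to\HH$ with $f(\rho_0(\gamma)t)=\rho(\gamma)f(t)$ for all $\gamma$
and $t$.
\end{definition}

\begin{proposition}\label{P:limit}
Let $\rho_j\to\rho_0$ be Veech representations, and let $\chi_j'$ be any Galois
conjugate of $\chi_{\rho_j}$. Then a subsequence of $(\chi_j')$ converges to a
character that is unitary or holomorphic.
\end{proposition}

\begin{proof}
Let $V_j$ be a plane with character $\chi_j'$, as in Lemma~\ref{L:planes}, and
choose a basis for which $H_j(i)$ is the identity. The action
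$\rho_j':\Pi\to\SL_2(\C)$ on $V_j$ preserves $J_j$, and
\begin{equation}\label{Eq:equiv}
\overline{\rho_j'(\gamma)}^{\top}H_j(\rho_j(\gamma)t)\,\rho_j'(\gamma)=H_j(t).
\end{equation}
Integrating the bound on first derivatives in Lemma~\ref{L:norm} gives
$H_j(t)\le e^{Cd(t,t')}H_j(t')$, where $d$ is hyperbolic distance and $C$ is
universal. By \eqref{Eq:equiv}, each sequence $\rho_j'(\gamma)$ is bounded.
Using the rest of Lemma~\ref{L:norm}, we pass to a subsequence along which
$\rho_j'\to\rho'$, $J_j\to J$, and $H_j\to H$ smoothly on compact sets, with
$H$ positive definite. Lemma~\ref{L:norm} and \eqref{Eq:equiv} persist in the
limit.

The function $u=\log\det H$ descends to $B$, where it is subharmonic and
Lipschitz for the hyperbolic metric. In a coordinate $q$ at a puncture, we
therefore have $u=O(\log\log|q|\inv)$. Applying the maximum principle to
$u+\eps\log|q|$ and letting $\eps\to0$, we see that on a small punctured disk
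$u$ is bounded above by its maximum on the boundary circle. So $u$ attains its
maximum on $B$, and it is constant. By Lemma~\ref{L:norm}(3),
\begin{equation}\label{Eq:split}
S\Theta=-\Theta\qquad\text{and}\qquad S\Theta^*=\Theta^*
\end{equation}
everywhere. These equations do not depend on the coordinate used to define
$\Theta$, so we now use $t$.

If $\Theta$ vanishes identically, then $H$ is constant and $\rho'$ is unitary.
Otherwise, \eqref{Eq:split} shows that $S$ has eigenvalues $1$ and $-1$ at some
point. As $\det S=\det J/\det H$ is constant and $\|S\|\le1$, it has these
eigenvalues at every point. Thus $J$ has signature $(1,1)$. After conjugating
$\rho'$ into $\SL_2(\R)$, we may identify the set of $J$-positive lines with
$\HH$. Let $f(t)$ be the $1$-eigenline of $S(t)$. This defines an equivariant
map $f:\HH\to\HH$.

Let $v(t)$ be a smooth local generator of this line. The adjoint of the first
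equation in \eqref{Eq:split} is $\Theta^*S=-\Theta^*$, so $\Theta^*v=0$. Since
$\bar\partial S=2\Theta^*S$, differentiating $Sv=v$ gives
$(S-1)\bar\partial v=-2\Theta^*v=0$. Hence $f$ is holomorphic. If $f$ were
constant, then so would be its $J$-orthogonal line, and with it $S$ and $H$,
contrary to assumption.
\end{proof}

\section{The holomorphic characters}\label{S:hol}

On a closed surface, holomorphic characters are parametrized by the branching
divisor of $f$, as in Hitchin's work \cite{Hi}. We need a version of this
description for $B$, in which the angles at the punctures vary as well.

\subsection{Cone angles}

Let $\rho$ and $f$ define a holomorphic character. The pullback by $f$ of the
hyperbolic metric descends to a metric on $B$, which is singular at the
critical points of $f$.

\begin{lemma}\label{L:angles}
At the $i$th puncture, this metric has either a cone point of angle
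$2\pi\vartheta_i>0$ or a cusp, in which case we set $\vartheta_i=0$. In either
case $\tr\rho(c_i)=\pm2\cos\pi\vartheta_i$. There are finitely many critical
points $p_1,\dots,p_k\in B$, and their orders $m_1,\dots,m_k\ge1$ satisfy
\begin{equation}\label{Eq:GB}
\sum_i\vartheta_i+\sum_l m_l<2h-2+n.
\end{equation}
In particular, $k\le2h-3+n$. Moreover, $\rho$ is irreducible over $\C$.
\end{lemma}

\begin{proof}
Normalize $\rho_0(c_i)$ to be $t\mapsto t+1$, and put $q=e^{2\pi it}$. By the
Schwarz lemma, $\rho(c_i)$ is not hyperbolic. Suppose it fixes a point of
$\HH$. In the disk model it is then a rotation by $2\pi\alpha$, with
$0\le\alpha<1$. The single-valued function $q^{-\alpha}f$ is
$O(|q|^{-\alpha})$, so it extends holomorphically to $q=0$. After moving the
value $f(0)$ to the origin when $\alpha=0$, we obtain $f=\zeta^{\vartheta_i}$
in a suitable coordinate $\zeta$ at the puncture, with $\vartheta_i>0$ and
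$\vartheta_i\equiv\alpha$ modulo $1$.

Otherwise, we may take $\rho(c_i)$ to be $w\mapsto w\pm1$. Then $e^{2\pi if}$
is a bounded nonvanishing function of $q$ with winding number $\pm1$. The sign
must be positive, and $f=(\log\zeta)/2\pi i$ in a suitable coordinate.

In both cases the critical points do not accumulate at the puncture. By
Gauss--Bonnet, the area of the metric is $2\pi$ times the difference between
the two sides of \eqref{Eq:GB}, and this area is positive.

If $\rho$ were reducible, it would fix a point of $\HH$ or of its boundary. In
the first case $|f|^2$, in the disk model, would be a bounded subharmonic
function on $B$, hence constant. In the second, $\rho$ would preserve a bounded
primitive of the area form, conjugate to $dx/y$. Stokes' theorem would then
make the area zero, because small circles around the singular points have
lengths tending to zero.
\end{proof}

\subsection{Counting parameters}

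By a theorem of Heins \cite{He}, a conformal metric of curvature $-1$ on a
compact Riemann surface, with finitely many cone points and cusps, is
determined by their positions and angles. We need to know that the resulting
parameters are analytic. Say that a subset of $\C^N$ has \emph{at most $m$
parameters} if it is covered by countably many images of real-analytic maps
from real-analytic manifolds of dimension at most $m$.

\begin{proposition}\label{P:parameters}
Let $T\subset\C^n$ be an algebraic set of dimension $b$. The set of holomorphic
characters that have $k$ critical points and satisfy
$(\tr\rho(c_1),\dots,\tr\rho(c_n))\in T$ has at most $2k+b$ parameters.
\end{proposition}

\begin{proof}
Fix the orders $m_l$ and the set of $i$ for which $\vartheta_i=0$. Let
$\mathcal B$ be the real-analytic manifold of choices of distinct points
$p_l\in B$ and of the remaining $\vartheta_i>0$. Choose a projective structure
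on $\overline B$. The Schwarzian derivative of $f$ is a meromorphic quadratic
differential on $\overline B$, with at most double poles at the punctures and
at the $p_l$. Its leading coefficients are $(1-\vartheta^2)/2$, where we put
$\vartheta=m_l+1$ at $p_l$. By Riemann--Roch, the differentials with these
leading coefficients form a real-analytic affine bundle
$\mathcal E\to\mathcal B$.

Each $e\in\mathcal E$ determines a Schwarzian equation, whose monodromy depends
analytically on $e$. We cover $\mathcal E$ by countably many open sets on which
we can fix generating loops and lifts of their monodromies to $\SL_2(\C)$,
making all possible choices of sign. In such an open set, let $\mathcal A$ be
the real-analytic subset on which the projective monodromy around each $p_l$ is
trivial, the resulting character of $\Pi$ is real, and its peripheral traces
lie in $T$. Call a point of $\mathcal A$ \emph{good} if it comes from a map
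$f:\HH\to\HH$ as above.

We claim that a good point $e_0$, with map $f$ and representation $\rho$, is
isolated in its fiber of $\mathcal A\to\mathcal B$. Let $e$ be a nearby point
of that fiber. Since $\rho$ is irreducible and the character at $e$ is real, we
may choose the solution $f_e$ close to $f$ on compact sets and with monodromy
in $\SL_2(\R)$. We check that $f_e$ takes values in $\HH$. By equivariance and
compactness, it suffices to do so on a small sector of angle $2\pi$ at each
singular point.

The exponent $\vartheta$ at such a point is constant on the fiber. The method
of Frobenius gives $f_e=M_e\circ w_e$, where the M\"obius map $M_e$ and the
normalized ratio of solutions $w_e$ depend continuously on $e$. If
$\vartheta>0$, then $w_e$ tends to $0$ at the vertex of the sector, uniformly
in $e$, and $M_{e_0}(0)\in\HH$. This is enough. If $\vartheta=0$, then
$w_e=(\log\zeta)/2\pi i+O(1)$ uniformly. The disk $M_e\inv(\HH)$ is invariant
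under $w\mapsto w+1$, and by continuity it is a half-plane
$\{\operatorname{Im}w>y_e\}$ with $y_e$ bounded. Again this is enough.

Thus $e$ is good. Its metric has the same singular points and angles as that of
$e_0$, so the two metrics agree by Heins' theorem. Then $f_e$ and $f$ differ by
an isometry, and $e=e_0$. This proves the claim.

A real-analytic set is a countable union of real-analytic manifolds
\cite{BiM}. By induction on dimension, we can write $\mathcal A$ as such a
union so that the projection to $\mathcal B$ has constant rank on each piece.
By the claim, a piece containing a good point is immersed in $\mathcal B$. Its
image lies in the set where $(\pm2\cos\pi\vartheta_i)_i\in T$ for some choice
of signs. Since $T\cap\R^n$ has real dimension at most $b$, this set has
dimension at most $2k+b$. The character maps of these pieces provide the
required cover.
\end{proof}

\subsection{Maximal branching in genus zero}

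When $h=0$ and $k=n-3$, the number $2k+n$ equals $\dim\Char$, and we need
different information. The representations in question are the supra-maximal
ones of Deroin and Tholozan, and the following is a case of their theorem that
such representations send no simple closed curve to a hyperbolic element
\cite{DT}.

\begin{lemma}\label{L:DT}
If $h=0$, $n\ge4$, and $k=n-3$, then $\sum\vartheta_i<1$ and
$|\tr\rho(c_1c_2)|\le2$.
\end{lemma}

\begin{proof}
By \eqref{Eq:GB}, we have $\sum\vartheta_i<1$ and every $m_l$ equals $1$. Let
the universal cover of $\PSL_2(\R)$ act on $\R$, with center generated by
$x\mapsto x+1$. The differential of $f$ lifts $\rho$ to a homomorphism into
this group, defined on the fundamental group of the unit tangent bundle of
$B-\{p_1,\dots,p_k\}$. The fiber goes to $x\mapsto x+1$. The velocity curve of
a small circle around a point of angle $2\pi\vartheta$ goes to an element with
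translation number $\vartheta$. Call these elements $C_1,\dots,C_n$ at the
punctures; at each $p_l$ the element is $x\mapsto x+2$.

By Poincar\'e--Hopf, the product of the $n+k$ velocity curves is the power
$n+k-2$ of the fiber. Hence $C_1\cdots C_n$ is translation by $n+k-2-2k=1$. The
local models in the proof of Lemma~\ref{L:angles} show that $C_i(x)\ge x$ for
all $i$ and $x$. Therefore $0\le C_1C_2(x)-x\le1$ for all $x$. But the
displacement of a lift of a hyperbolic element takes values on both sides of
an integer.
\end{proof}

\section{Veech groups near a lattice}\label{S:main}

The goal of this section is the following result.

\begin{theorem}\label{T:main}
Suppose $(h,n)\ne(0,3)$. There are an open neighborhood $U$ of $\rho_0$ in
$\Hom(\Pi,\SL_2(\R))$ and a closed algebraic subset $Z\subset\Char$, defined
over $\Q$ and of codimension at least $\max(1,2h)$, such that $Z$ contains the
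character of every Veech representation in $U$.
\end{theorem}

\subsection{Limits of Galois orbits}

In what follows, subvarieties are closed and defined over $\Q$, and
irreducibility and Zariski density are understood over $\Q$.

\begin{definition}
An irreducible subvariety $Y\subset\Char$ is a \emph{limit variety} if, for
every neighborhood $U$ of $\rho_0$, the characters of Veech representations in
$U$ that lie in $Y$ are Zariski dense in $Y$.
\end{definition}

Fix a limit variety $Y$. It has only countably many proper subvarieties. We can
therefore choose Veech representations $\rho_j\to\rho_0$ with characters in
$Y$, such that each proper subvariety contains $\chi_{\rho_j}$ for only
finitely many $j$. In particular, $\chi_{\rho_0}\in Y$. Let $\mu_j$ be the
uniform probability measure on the Galois orbit of $\chi_{\rho_j}$. By
Proposition~\ref{P:limit}, these orbits stay in a compact set. After passing to
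a subsequence, $\mu_j$ converges weakly to a probability measure $\mu$ on
$Y(\C)$, and every character in the support of $\mu$ is unitary or holomorphic.

Suppose $F\in\Z[x_1,\dots,x_N]$ does not vanish identically on $Y$. For large
$j$, the product of its values on the $j$th orbit is a nonzero integer. Since
$\log|F|$ is upper semicontinuous, we obtain the classical inequality
\begin{equation}\label{Eq:integer}
\int\log|F|\,d\mu\ge0.
\end{equation}
The next two lemmas come from two choices of $F$.

\begin{lemma}\label{L:null}
A set with at most $m$ parameters is $\mu$-null if $m<\dim Y$.
\end{lemma}

\begin{proof}
Let $d=\dim Y$. By countable additivity, it suffices to treat the image $E$ of
the closed unit polydisk in $\C^m$ under a map $\Phi$ that is holomorphic near
the closed polydisk of radius $e$. Choose $d$ of the coordinates that are
algebraically independent on $Y$. For a large integer $L$, consider the
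polynomials in these coordinates with degree less than $L$ in each variable and
with integer coefficients in $[0,e^L]$. There are at least $\exp(L^{d+1})$ of
them. They are bounded by $e^{CL}$ on the support of $\mu$ and on the image of
the larger polydisk, where $C$ does not depend on $L$. After composition with
$\Phi$, the Taylor coefficient of index $\alpha$ of each of them has absolute
value at most $e^{CL-|\alpha|}$.

Fix a positive integer $A$. There are at most $(AL)^m$ indices with
$|\alpha|<AL$. Specifying the corresponding coefficients to within $e^{-AL}$
allows only $\exp(O(L^{m+1}))$ possibilities, the implied constant depending on
$A$. For large $L$, two of our polynomials therefore agree to this precision.
Their difference $F$ does not vanish identically on $Y$, and for large $L$ it
satisfies
\[
|F|\le e^{(C+1)L}\ \text{on the support of }\mu,\qquad
|F|\le e^{(C+1-A)L}\ \text{on }E.
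\]
By \eqref{Eq:integer}, $\mu(E)\le(C+1)/A$. Since $A$ was arbitrary, $\mu(E)=0$.
\end{proof}

The second lemma is an instance of Breuillard's height gap \cite{Br}. We follow
the idea of Chen, Hurtado, and Lee \cite{CHL}, who deduce that gap from the
existence of almost laws.

\begin{lemma}\label{L:unitary}
The measure $\mu$ is not concentrated on unitary characters.
\end{lemma}

\begin{proof}
Thom \cite{Th} proved that for each $\eps>0$ there is a nontrivial word in two
letters whose value on every pair of elements of $\SU(2)$ is within $\eps$ of
the identity. Evaluate it on two members of a free basis to get an element
$w\ne1$ of $\Pi$. Since $\rho_0$ uniformizes $B$, there is a conjugate $w'$ of
$w$ such that $\rho_0(w)$ and $\rho_0(w')$ have no common fixed point on the
Riemann sphere. The integer polynomial $F=\tr[w,w']-2$ is then nonzero at
$\chi_{\rho_0}\in Y$. For small $\eps$, we have $|F|\le1/2$ at every unitary
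character. Now apply \eqref{Eq:integer}.
\end{proof}

\subsection{The dimension of a limit variety}

Write $\tau_i$ for the function $\tr c_i$ on $\Char$, and let $b(Y)$ be the
dimension of the image of $Y$ under $(\tau_1,\dots,\tau_n)$.

\begin{proposition}\label{P:dimension}
Every limit variety satisfies $\dim Y\le b(Y)+4h-6+2n$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:angles} and Proposition~\ref{P:parameters}, the holomorphic
characters in $Y$ have at most $2(2h-3+n)+b(Y)$ parameters. If $\dim Y$ were
larger, they would be $\mu$-null by Lemma~\ref{L:null}. This contradicts
Lemma~\ref{L:unitary}.
\end{proof}

In genus zero we must also rule out equality. For later use, we allow some of
the peripheral traces to be tied together. Write $\tau_0=\tr c_1c_2$.

\begin{proposition}\label{P:sphere}
Let $h=0$ and $n\ge4$. Suppose that $Y\subset\Char$ is irreducible, that
$\dim Y\ge b(Y)+2n-6$, and that $(\tau_0,\dots,\tau_n)$ maps $Y$ onto a dense
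subset of a linear space defined by some (possibly no) equations
$\tau_i=\tau_l$ with $i,l\ge1$. Then $Y$ is not a limit variety.
\end{proposition}

\begin{proof}
Suppose it is, and take $\rho_j$ and $\mu$ as above. The holomorphic characters
with $k<n-3$ are $\mu$-null, by Proposition~\ref{P:parameters} and
Lemma~\ref{L:null}. So almost every character is unitary or satisfies the
conclusions of Lemma~\ref{L:DT}. Choose $s$ of the $\tau_i$ that form
coordinates on the linear space, and let $\nu$ be the image of $\mu$ in these
coordinates. Then $\nu$ is supported in the cube $[-2,2]^s$.

Its support omits the point $\tau_0=-2$, $\tau_1=\dots=\tau_n=1$. Indeed, a
unitary character satisfies
\[
\tau_0^2+\tau_1^2+\tau_2^2-\tau_0\tau_1\tau_2=\tr[c_1,c_2]+2\le4,
\]
while the left side equals $8$ at this point. A holomorphic character near this
point has every $\vartheta_i>1/4$, contrary to $\sum\vartheta_i<1$.

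Write each of the $s$ coordinates of $\chi_{\rho_j}$ as $\xi+\xi\inv$. We
obtain points $\xi_j\in(\overline\Q^{\,*})^s$ whose coordinates are algebraic
units. The quantity $|\log|\xi||$ is a continuous function of $\xi+\xi\inv$
that vanishes on $[-2,2]$, so the Weil heights of the $\xi_j$ tend to zero. By
the choice of the $\rho_j$, each proper algebraic subgroup of the torus
contains $\xi_j$ for only finitely many $j$. Under these two conditions, Bilu's
theorem \cite{Bi} says that the Galois orbits of the $\xi_j$ become
equidistributed for Haar measure on $(S^1)^s$. Then the support of $\nu$ is the
whole cube, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
For each open neighborhood $U$ of $\rho_0$, take the Zariski closure of the
characters of the Veech representations in $U$. By the Noetherian property,
these closures stabilize to some $Z$, possibly empty, as $U$ shrinks. Each
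irreducible component $Y$ of $Z$ is a limit variety, since otherwise a smaller
$U$ would give a smaller closure. As $b(Y)\le n$,
Proposition~\ref{P:dimension} gives $\dim Y\le4h-6+3n=\dim\Char-2h$.

If $h=0$ and $n\ge4$, then $\tau_0,\dots,\tau_n$ are algebraically independent
on $\Char$, because the lengths of the corresponding curves on a sphere with
$n$ holes can be chosen freely. Proposition~\ref{P:sphere} then shows that
$Y\ne\Char$.
\end{proof}

\begin{corollary}\label{C:tori}
The marked once-punctured tori whose uniformizing representation has a lift
that is a limit of Veech representations form a closed discrete subset of
Teichm\"uller space, and they have algebraic traces. In particular, this
applies to every once-punctured torus group contained in a geometric limit of
Veech groups.
\end{corollary}

\begin{proof}
Take $h=n=1$, let $\rho_0$ be arbitrary, and let $U$ and $Z$ be as in the proof
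above. Each component $Y$ of $Z$ satisfies $\dim Y\le b(Y)\le1$. So $Y$ is
either finite or a curve on which $\tau_1$ takes each value finitely often.
Hence $Z\cap\{\tau_1=-2\}$ is a finite set defined over $\Q$. It contains the
character of every once-punctured torus representation in $U$ that is a limit
of Veech representations.
\end{proof}

This discrete set is not empty, since it contains the torus uniformized by the
commutator subgroup of $\SL_2(\Z)$.

\section{Schottky groups with large limit sets}\label{S:schottky}

A representation of the free group $F_r$ in $\SL_2(\R)$ is \emph{Schottky} if
it is discrete and sends every nontrivial element to a hyperbolic matrix. This
is an open condition.

\begin{corollary}\label{C:open}
For each $r\ge2$ there is a nonempty open set of Schottky representations of
$F_r$ whose images are not contained in the Veech group of any translation
surface, nor in any geometric limit of Veech groups. The quotient surface may
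be taken to have any topological type other than a pair of pants.
\end{corollary}

\begin{proof}
Choose $B$ of the given topological type; for example, $(h,n)=(1,r-1)$. Opening
its cusps slightly shows that the neighborhood $U$ of Theorem~\ref{T:main}
contains a nonempty open set of Schottky representations. Remove from it the
preimage of $Z$, which is closed and nowhere dense.
\end{proof}

The hypothesis of being near a lattice can be expressed through the critical
exponent $\delta(\rho)$, which is the Hausdorff dimension of the limit set.
Below, a pair of pants has geodesic boundary and embedded interior, but two of
its cuffs may coincide.

\begin{theorem}\label{T:exponent}
For every $r\ge2$ and $\eps>0$ there is $\delta_0<1$ with the following
property. Let $\rho$ be a Schottky representation of $F_r$ with
$\delta(\rho)>\delta_0$, such that $\HH/\rho(F_r)$ contains no pair of pants
whose cuffs are all shorter than $\eps$. Then the Veech representations in some
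neighborhood of $\rho$ lie in a proper algebraic subset of
$\Hom(F_r,\SL_2(\R))$.
\end{theorem}

\begin{proof}
Otherwise there are counterexamples $\rho_j$ with
$\delta_j=\delta(\rho_j)\to1$. The bottom of the spectrum of the Laplacian on
$\HH/\rho_j(F_r)$ is $\delta_j(1-\delta_j)$ \cite{Su}. By Cheeger's inequality,
there are compact connected domains $\Omega_j$ whose ratio of perimeter to area
tends to zero. We may fill in all disks bounded by their boundary curves. The
isoperimetric inequality in curvature $-1$ \cite{BZ} gives
\[
\operatorname{area}(\Omega_j)\le\operatorname{length}(\partial\Omega_j)
+2\pi\max(0,-\chi(\Omega_j)),
\]
where $\chi$ now denotes Euler characteristic, and $-\chi(\Omega_j)\le r-1$.
Hence the perimeter tends to zero, and $\chi(\Omega_j)<0$ for large $j$.

Replace $\Omega_j$ by the homotopic subsurface with geodesic boundary. Pass to
a subsequence, cut along all simple closed geodesics whose lengths tend to
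zero, and select a component $\Sigma_j$. We may assume that the $\Sigma_j$ have
a fixed genus $h$ and a fixed number $n$ of boundary curves, and that the same
$p$ pairs of boundary curves are glued to each other in $\HH/\rho_j(F_r)$. By
Mumford's compactness theorem, after choosing markings and conjugating, we may
also assume that the restrictions of the $\rho_j$ to $\Pi=\pi_1(\Sigma_j)$
converge to a representation $\rho_0$ as in \S\ref{S:background}. By
hypothesis, $(h,n)\ne(0,3)$.

Let $\mathcal T$ be the space of marked hyperbolic structures with geodesic
boundary on this subsurface for which paired boundary curves have equal
lengths. We regard it as a subset of $\Char$, using the signs of $\rho_0$. It
is a connected real-analytic manifold of dimension $6h-6+3n-p$. In
Fenchel--Nielsen coordinates one sees that the representations near $\rho_j$
restrict to an open subset of $\mathcal T$. So the Zariski closure $Y$ of
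$\mathcal T$ is irreducible, and for each large $j$ it is the closure of the
image of the restriction map from $\Hom(F_r,\SL_2)$.

We have $b(Y)=n-p$ and $\dim Y\ge b(Y)+6h-6+2n$. If $h\ge1$, then $Y$ is not a
limit variety, by Proposition~\ref{P:dimension}. If $h=0$, the same follows
from Proposition~\ref{P:sphere}: paired boundary elements are conjugate up to
inversion in $F_r$, so their traces agree on $Y$, and the lengths of the
boundary curves and of $c_1c_2$ are otherwise independent.

Thus there are an open neighborhood $U$ of $\rho_0$ and a proper subvariety
$Y'\subset Y$ that contains every character in $Y$ of a Veech representation in
$U$. For large $j$, the restriction of $\rho_j$ lies in $U$. Restrictions of
Veech representations are Veech representations, so all Veech representations
near $\rho_j$ lie in the preimage of $Y'$. This is a proper algebraic subset,
contrary to the choice of $\rho_j$.
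\end{proof}

\begin{remark}
Our arguments use compactness, and they give no explicit $U$, $Z$, or
$\delta_0$. It is natural to ask whether $\delta_0$ can be chosen independently
of the rank, and whether the algebraicity in Corollary~\ref{C:tori} holds in
every signature.

Two further questions raised by \cite{Bo} are not settled here. Our
restrictions apply to a noncompact surface whenever its Veech group lies in a
geometric limit of Veech groups of compact ones, as happens for the infinite
Arnoux--Yoccoz surface. We do not know whether they hold for every surface of
finite area; there, a Galois conjugate of the plane spanned by $dx$ and $dy$
need not have finite Hodge norm. Also, since we work near lattices, we obtain
no information on whether the Veech group of a compact surface can be virtually
cyclic and contain a hyperbolic element.
\end{remark}

\section*{Appendix. The smallest case: three cusps}

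When $(h,n)=(0,3)$, the peripheral traces identify $\Char$ with $\C^3$.
Proposition~\ref{P:limit} still applies. It shows that if Veech representations
converge to $\rho_0$, then their Galois conjugates accumulate only on the cube
$[-2,2]^3$. But the Schwarz triangle maps provide holomorphic characters at the
points of this cube that are not unitary. The cube contains a Zariski dense set
of complete Galois orbits, formed from the numbers $2\cos(2\pi a/m)$, so our
method yields no equation. We do not know whether Theorem~\ref{T:main} is true
in this case.

The same lattice shows that limit varieties can have positive dimension. For
distinct odd primes $p$ and $q$, the triangle group with signature
$(p,q,\infty)$ is the image in $\PSL_2(\R)$ of a Veech group \cite{BM,Ho}. Its
standard generators define a Veech representation with character
\[
\left(\pm2\cos\frac\pi p,\ \pm2\cos\frac\pi q,\ \pm2\right).
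\]
As $p,q\to\infty$, these representations accumulate at lifts of the
uniformizing representation of the thrice-punctured sphere, and for some choice
of signs they produce a limit variety of dimension $2$. By restricting to
subgroups of finite index, we obtain a limit variety of dimension $2$ for every
finite cover of the thrice-punctured sphere. Hence the set $Z$ in
Theorem~\ref{T:main} cannot in general be taken to be finite.

\end{document}
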